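# Tagged particles in fields of moving scatterers: Fermi acceleration at fixed coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a classical particle in the force field of a Poisson distribution of freely moving scatterers, in dimension $d\ge3$. The potential and the density are fixed and need not be small. For almost every initial velocity we prove that the kinetic energy grows like $t^{2/5}$ and the displacement like $t$, as the theory of stochastic acceleration predicts. More precisely, the rescaled speed and position converge jointly to an explicit diffusion, and the limit law of $X_t/t$ depends neither on the potential nor on the density. We also prove that the particle returns to arbitrarily small speeds infinitely often if $d\le5$, while its speed tends to infinity if $d\ge6$.

**Contents.** 1. Introduction. 2. Mathematical framework. 3. Computation of the time scales and of the limit equation. 4. Long time limits: main results. 5. Justification of the Fokker–Planck approximation at high speed. 6. Proofs. A. The diffusion matrix.

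## 1 Introduction

This paper is concerned with the long time behaviour of the Newton equations
$$
\frac{dX}{dt}=V,\qquad \frac{dV}{dt}=-\nabla W(X,t),\qquad W(x,t)=\sum_k\Phi(x-y_k-w_kt),\tag{1.1}
$$
where the positions $y_k$ and the velocities $w_k$ of the scatterers are random. This is the mechanism of acceleration by moving clouds proposed by Fermi [F]. Kinetic theory has predicted since [SS] that $|V_t|$ grows like $t^{1/5}$. To our knowledge, this law has been proved only after replacing the Newton equations by a Markov chain, and then for $d>5$ and a large initial speed [SD]. We prove it for (1.1) itself in every dimension $d\ge 3$.

Our starting point is the approach of Nota, Velázquez and Winter [NVW] to kinetic limits. They follow a tagged particle along a straight line through the random field of the moving scatterers, for a time which is long compared with a collision and short compared with the kinetic time. The fluctuations of the force and its first order response then give the coefficients of a Fokker–Planck equation. In [NVW] the small parameter is the strength of the interaction. Equation (1.1) has no such parameter, and we use instead $1/|V_t|$, which the dynamics itself makes small. The fields are described in Section 2, and the resulting coefficients and time scales in Section 3. The results are stated in Section 4.

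Two difficulties arise because time is unbounded. The first is that the particle meets scatterers which it has met before. In Section 5 we justify the Fokker–Planck approximation with an error that accounts for all such encounters. The basic input is the decay like $|t-s|^{-d}$ of the correlations of a freely moving gas.

The second difficulty is that, in the physical dimension, the particle keeps returning to speeds of order one, where no approximation is available. These returns are controlled in Section 6 by an ergodic theorem for an infinite invariant measure. We prove it by inserting a single very fast scatterer in the field.

## 2 Mathematical framework

### 2.1 The field of the moving scatterers

We assume throughout that $d\ge3$ and that:

- $\Phi\in C^\infty(\mathbb R^d)$ is radial, supported in the unit ball and not identically zero. Its sign and size are arbitrary.
- $g$ is radial and positive, and $g(w)\le C_j(1+|w|)^{-j}$ for every $j$. Maxwellians are admissible.

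The scatterers $z=(y,w)$ form a Poisson process $\omega$ with intensity $\mu(dz)=dy\,g(w)dw$ and law $\mathbb P$. We write
$$\rho=\int g\,dw,\qquad \sigma^2=\rho^{-1}\int w_1^2\,g\,dw .$$
Unless stated otherwise, $X_0=0$. We use the variables
$$E_t=\tfrac12|V_t|^2+W(X_t,t),\qquad r_t=(2E_t)_+^{1/2},\qquad n_t=V_t/|V_t|,$$
with $n_t$ a fixed unit vector if $V_t=0$. Notice that $\dot E=\partial_tW(X_t,t)$.

Fix $\delta=1/(100d)$ and define
$$
\mathcal N(x,t)=\sum_{z\in\omega}(1+|w|)\mathbf 1_{\{|x-y-wt|\le1\}},\qquad
\Gamma=1+\sup_{x,t}\frac{\mathcal N(x,t)}{(1+|x|+|t|)^{\delta/10}} .
$$
The functions $W,\nabla W,\nabla^2W,\partial_tW$ and $\nabla\partial_tW$ are bounded by $C\mathcal N$.

**Lemma 2.1.** *All moments of $\Gamma$ are finite. Almost surely all solutions of (1.1) are global and, with $\Gamma_0=\Gamma+|X_0|+|V_0|$,*
$$
\mathcal N(X_t,t)\le C\Gamma_0^2(1+|t|)^{\delta},\qquad |V_t|+r_t\le C\Gamma_0(1+|t|)^{(1+\delta)/2}.\tag{2.1}
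$$

**Proof.** The supremum of $\mathcal N$ over a unit cube containing $(x_0,t_0)$ is at most
$$\sum_{z\in\omega}(1+|w|)\mathbf 1_{\{|x_0-y-wt_0|\le C(1+|w|)\}}.$$
This Poisson sum has all moments, and its law does not depend on $(x_0,t_0)$. Summing a high moment over a lattice of cubes proves the first claim.

The quantity $R=1+|t|+\max_{|s|\le|t|}|X_s|$ satisfies $R\le\Gamma_0(1+|t|)+C\Gamma t^2R^{\delta/10}$. Hence $R\le C\Gamma_0^2(1+|t|)^4$, which gives global existence and the first bound. The second follows by integrating $\dot E=\partial_tW$. ∎

Let $v_0$ be a sufficiently large constant. When $v=|V_0|\ge v_0$, we set
$$K=v^\delta,\qquad \mathcal G=\{\Gamma\le v^{\delta/4}\},$$
and we call a scatterer *slow* if $|w|\le K$. Then
$$
\mathbb P(\mathcal G^c)\le C_jv^{-j}\ \text{ for all }j,\qquad \mathcal N(x,t)\le K\ \text{ on }\mathcal G\text{ for }|x|,|t|\le v^5.\tag{2.2}
$$
In particular, on $\mathcal G$ only slow scatterers act in this region. Removing a scatterer from a configuration in $\mathcal G$ gives a configuration in $\mathcal G$.

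### 2.2 The field seen from the tagged particle

Define
$$\theta_t(V_0,\omega)=\big(V_t,\{(y+wt-X_t,w):z\in\omega\}\big),\qquad \nu=dV_0\otimes\mathbb P .$$

**Lemma 2.2.** *The flow $\theta_t$ preserves the infinite measure $\nu$.*

**Proof.** Let $F\ge0$. By translation invariance we can compute $\int F\circ\theta_t\,d\nu$ by starting the particle at a point $x$ with any probability density $\chi$. The change of variables $(x,V_0)\mapsto(x',V')=(X_t,V_t)$ has Jacobian one. For fixed $x'$, the configuration seen from $(x',t)$ has law $\mathbb P$. Moreover $x-x'$ is a function $\Delta$ of this configuration and of $V'$. The integral therefore equals $\int d\nu\,F\int\chi(x'+\Delta)dx'=\int F\,d\nu$. ∎

The *data at time $s$* consist of $V_s$, together with the relative positions and the velocities of the scatterers within distance $1$ of $X_s$. Let $\mathcal F_t$ be generated by the data at all times $s\le t$, negative times included, and let $\mathcal F=\bigvee_t\mathcal F_t$.

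The measure $\nu$ is $\sigma$-finite on $\mathcal F_t$, and $\mathbb E[\,\cdot\,|\mathcal F_t]$ denotes conditional expectation under $\nu$. For $t\ge0$ the variable $V_0$ is $\mathcal F_t$-measurable. Hence this is also the conditional expectation under $\mathbb P$, for almost every fixed $V_0$.

The set swept by the past trajectory is
$$S=\{z:\ |X_s-y-ws|\le1\text{ for some }s\le0\}.$$
Solving (1.1) backwards until the first contact with $z$, we see that, for fixed $V_0$,
$$
z\in S(\omega+\delta_z)\iff z\in S(\omega),\quad\text{and adding }z\notin S\text{ changes no data at times }s\le0.\tag{2.3}
$$

We will use the Mecke formula [LP, Theorem 4.1],
$$\mathbb E\sum_{z\in\omega}F(z,\omega)=\int\mathbb E\,F(z,\omega+\delta_z)\,\mu(dz).$$
We will also use that, if a $C^1$ curve $\xi$ satisfies $|\xi|\ge2$ at one time of an interval $I$ and $|\xi|\le1$ at another, then
$$\int_I|\dot\xi|\,\mathbf 1_{\{|\xi|\le2\}}\,ds\ge1.\tag{2.4}$$

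## 3 Computation of the time scales and of the limit equation

As in [NVW, Section 3.2], the diffusion matrix is the time integral of the force correlation along a straight line:
$$
D(V)=\int A(V-w)g(w)\,dw,\qquad A(u)=\int d\xi\int_0^\infty\nabla\Phi(\xi)\otimes\nabla\Phi(\xi-su)\,ds .
$$
Let $\bar\Phi(x')=\int_{\mathbb R}\Phi(x',s)ds$ for $x'\in\mathbb R^{d-1}$, and set
$$
\alpha=\frac1{2(d-1)}\int|\nabla\bar\Phi|^2dx',\qquad a=(d-1)\alpha\rho\sigma^2,\qquad \kappa=\frac1{d(d-1)\alpha\rho}.
$$
We check in Appendix A that $\alpha>0$, that $A(u)$ is symmetric with $A(u)u=0$, and that
$$D(vn)=D_\parallel(v)\,n\otimes n+D_\perp(v)(I-n\otimes n)$$
for unit vectors $n$, where
$$
D_\perp=\frac{\alpha\rho}v+O(v^{-3}),\qquad D_\parallel=\frac a{v^3}+O(v^{-5}),\qquad D_\parallel'=-\frac{3a}{v^4}+O(v^{-6}).\tag{3.1}
$$

The rest of this section is formal and serves to introduce two operators. According to (3.1), the direction of the velocity changes on the time scale $v^3$ and its modulus on the time scale $v^5$. Keeping the leading terms of $V\cdot\nabla_x+\nabla_V\cdot D\nabla_V$ in the variables $V=rn$, we obtain
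$$
\mathcal A=r\,n\cdot\nabla_x+\alpha\rho\,r^{-3}\Delta_n+a\,r^{1-d}\partial_r\big(r^{d-4}\partial_r\big),\tag{3.2}
$$
where $\Delta_n$ is the Laplacian of $S^{d-1}$.

For times of order $\lambda$, the natural variables are $\zeta=r^5/\lambda$ and $\eta=x/\lambda$. Eliminating the fast variable $n$ leads to
$$
\mathcal L=25a\,\zeta\,\partial_\zeta^2+5ad\,\partial_\zeta+\kappa\,\zeta\,\Delta_\eta .
$$
This is the generator of
$$
dZ=5ad\,dt+\sqrt{50aZ}\,d\mathcal B^0,\qquad dY=\sqrt{2\kappa Z}\,d\mathcal B,\qquad Z_0=0,\quad Y_0=0,\tag{3.3}
$$
where $\mathcal B^0$ and $\mathcal B$ are independent Brownian motions in $\mathbb R$ and $\mathbb R^d$. The process $2Z/(25a)$ is a squared Bessel process of dimension $2d/5$. Hence (3.3) has a unique solution, which does not explode [RY, Chapter XI].

## 4 Long time limits: main results

The assumptions are those of Section 2.1.

**Theorem 4.1.** *For Lebesgue almost every $V_0\in\mathbb R^d$, the solution of (1.1) satisfies*
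$$
\Big(\frac{|V_{\lambda t}|^5}{\lambda},\ \frac{X_{\lambda t}}{\lambda}\Big)_{t\ge0}\ \Longrightarrow\ (Z_t,Y_t)_{t\ge0}\qquad\text{as }\lambda\to\infty,
$$
*in law under $\mathbb P$, for the topology of locally uniform convergence. In particular, as $t\to\infty$:*

*(I) The law of $t^{-1/5}|V_t|$ converges to the law with density proportional to $r^{d-1}e^{-r^5/(25a)}$.*

*(II) For every $k\in\mathbb R^d$,*
$$\mathbb E\,e^{ik\cdot X_t/t}\longrightarrow\Big(\cosh\frac{5\sigma|k|}{\sqrt d}\Big)^{-d/5}.$$

The second result concerns individual trajectories.

**Theorem 4.2.** *The following holds for almost every $V_0$ and almost every $\omega$.*

*(I) $\max_{0\le s\le t}|V_s|=t^{1/5+o(1)}$ as $t\to\infty$.*

*(II) If $d\in\{3,4,5\}$, then $\liminf_{t\to\infty}|V_t|=0$. If $d\ge6$, then $|V_t|\to\infty$.*

**Remark 4.3.** Only the velocity dispersion $\sigma$ of the scatterers appears in the limit law of $X_t/t$. A stronger potential accelerates the particle faster, but it also shortens its mean free path. The two effects compensate exactly, since $a\kappa=\sigma^2/d$.

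**Remark 4.4.** The exponent $1/5$ was obtained from a Fokker–Planck equation by Spitzer and Schwarzschild [SS], for stars deflected by moving clouds. For random time-dependent potentials, the growth of the energy and of the displacement was studied formally in [GFZ, R]. It was studied by a random walk approximation and numerically in [ADLP].

**Remark 4.5.** The closest rigorous results that we know are the following. Soret and De Bièvre [SD] obtain the exponent $2/5$ of the energy for a Markov chain modelling successive collisions. Their result holds with high probability, for $d>5$ and a large initial speed. Dolgopyat and Koralov [DK] treat the Newton equations in a static Poisson force field which is not a gradient, for $d\ge4$ and a large initial speed. There the energy grows like $t^{2/3}$. In both works the particle stays, with high probability, away from small speeds. By Theorem 4.2 this fails for (1.1) when $d\le5$.

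Limits in which the interaction tends to zero are treated in [KP, KR] for static fields, and in [BL] for a tagged particle in a free gas with $d\ge4$. The comparison of the trajectories with and without one scatterer, which we use in Section 5.3, also underlies [BL].

**Remark 4.6.** The proofs do not cover $d\le2$, potentials of infinite range, or oscillating scatterers with fixed centres.

## 5 Justification of the Fokker–Planck approximation at high speed

### 5.1 Persistence of the velocity

Let $\gamma=3-10\delta$ and, with $v=|V_0|$,
$$\mathcal P=\{|V_t-V_0|\le v/10\ \text{ for all }|t|\le v^\gamma\}.$$

**Lemma 5.1.** *For $v\ge v_0$ and every $j$ we have $\mathbb P(\mathcal P^c)\le C_jv^{-j}$.*

**Proof.** Since $g$ is even, it suffices to consider $t\ge0$. Delete the scatterers which are not slow. Let $\tau$ be the minimum of $v^\gamma$ and the first time at which $|V_t-V_0|=v/10$. On $\mathcal G$ the deletion does not affect the motion up to time $\tau$.

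Let $e=V_0/v$, and consider the moving hyperplane $\Pi_t=\{x:e\cdot x=e\cdot X_t+1\}$. Up to time $\tau$ we have $e\cdot(V_t-w)\ge0.8v$. Thus each scatterer crosses $\Pi_t$ at most once, and exerts no force before doing so. We reveal the scatterers as they cross. By the independence property of the Poisson process, the crossings $(t,x,w)$, with $x\in\Pi_t$, have predictable intensity
$$e\cdot(V_t-w)\,g(w)\mathbf 1_{\{|w|\le K\}}\,dt\,dx\,dw .$$

Associate with a crossing the impulse along a straight line,
$$J=-\int_0^\infty\nabla\Phi\big(X_t-x+s(V_t-w)\big)ds .$$
Then $|J|\le C/v$, and $J=0$ unless $|x-X_t|\le C$. Moreover
$$\int_{\Pi_t}J\ e\cdot(V_t-w)\,dx=-\int_{\mathbb R^d}\nabla\Phi=0 .$$
The sum $M_t$ of these impulses up to time $t\wedge\tau$ is therefore a martingale. Its jumps are at most $C/v$ and its predictable variation is at most $Cv^{\gamma-1}$. Bernstein's inequality for martingales gives
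$$\mathbb P\big(\sup_t|M_t|>v/20\big)\le C\exp(-cv^{10\delta}).$$

We now work on $\mathcal G$. A scatterer acts only during a time $3/v$ after its crossing. In this time the trajectory deviates from its tangent by $O(Kv^{-2})$, so the true impulse is $J+O(Kv^{-3})$. By (2.2), at most $CK$ scatterers contribute in each time interval of length $1/v$. The passages which are incomplete at time $0$ or at time $\tau$ contribute $O(K/v)$. Hence
$$|V_\tau-V_0-M_\tau|\le CK^2v^{\gamma-2}+CK/v=o(v).$$
If also $|M_\tau|\le v/20$, then $|V_\tau-V_0|<v/10$, and so $\tau=v^\gamma$. ∎

### 5.2 Repeated encounters

For $v\ge v_0$ define
$$\mathcal C_t=\{z\text{ slow}:|X_t-y-wt|\le5\},\qquad \Omega=\int_1^2\mu(S\cap\mathcal C_t)\,dt ,$$
and let $q=2d-\frac{41}{10}$.

**Lemma 5.2.** *We have $\int_{\{v\ge v_0\}}v^{q+\delta}\,\Omega\,d\nu<\infty$. Moreover, $\nu$-almost everywhere, $|V_k|=O(k^{0.34})$ as $k\to\infty$ through the integers.*

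**Proof.** For $|s|\ge1$ let $U_s=\{|V_s|>2|V_0|+|s|^{1/\gamma}\}$. On $U_s$ we have $|s|<|V_s|^\gamma$ and $|V_0-V_s|>|V_s|/2$, so $\theta_s(V_0,\omega)\notin\mathcal P$. By Lemmas 2.2 and 5.1, for every $j\ge0$,
$$
\int_{U_s}|V_s|^j\,d\nu\le\int_{\mathcal P^c\cap\{|V_0|^\gamma>|s|\}}|V_0|^j\,d\nu\le C_j|s|^{-2}.\tag{5.1}
$$
Since $1/\gamma<0.34$, the second claim follows from the Borel–Cantelli lemma.

As $\Omega\le C$, the set $\mathcal P^c$ gives a finite contribution to the integral. On $\mathcal P$, let $t\in[1,2]$ and $z\in\mathcal C_t$. For $s\in[-v^\gamma,0]$,
$$|X_s-y-ws|\ge(0.9v-K)(t-s)-5>2 .$$
Thus, if $z\in S$, we can apply (2.4) on $(-\infty,-v^\gamma]$. Using $x=y+wt$ as a variable, we get
$$
\begin{aligned}
\mu(S\cap\mathcal C_t)&\le\int_{|x-X_t|\le5}dx\int_{-\infty}^{-v^\gamma}ds\int g(w)(|w|+|V_s|)\mathbf 1_{\{|X_s-x+w(t-s)|\le2\}}dw\\
&\le C\int_{-\infty}^{-v^\gamma}\frac{1+|V_s|}{|s|^d}\,ds .
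\end{aligned}
$$
We insert $|V_s|\le2v+|s|^{1/\gamma}+|V_s|\mathbf 1_{U_s}$. The last term gives a finite contribution by (5.1), because $v\le|V_s|$ on $U_s$. The others give $Cv^{1-\gamma(d-1)}$. This is integrable against $v^{q+\delta}dV_0$, since
$$q+\delta+1-\gamma(d-1)+d=-\tfrac1{10}+(10d-9)\delta<0 .\qquad∎$$

### 5.3 The conditional drift

For a smooth function $f(x,r,n)$ on $\mathbb R^d\times[0,\infty)\times S^{d-1}$, write $f_t=f(X_t,r_t,n_t)$. For integers $k\ge0$ set
$$H_k[f]=\mathbb E[f_{k+1}\,|\,\mathcal F_k],\qquad b_k[f]=\mathbb E[f_{k+2}-f_{k+1}\,|\,\mathcal F_k].$$
We always assume that
$$|f(x,r,n)-f(x',r',n')|\le C_0(1+r+r'+|x-x'|)^5.\tag{5.2}$$
By (2.1) these variables are integrable under $\mathbb P$, and
$$H_k[f]-\sum_{j<k}b_j[f]\quad\text{is an }(\mathcal F_k)\text{-martingale.}\tag{5.3}$$
The delay of one unit of time in $b_k$ allows a fast particle to leave the scatterers which act on it at time $k$.

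**Proposition 5.3.** *There is an $\mathcal F_0$-measurable function $B\ge0$, with*
$$\int(1+|V_0|)^qB\,d\nu<\infty,\tag{5.4}$$
*which has the following property. Let $v=|V_k|$ and $B_k=B\circ\theta_k$. Let $\Lambda\ge0$ and $c$ be $\mathcal F_k$-measurable. Suppose that, whenever $v\ge v_0$, $|x-X_k|\le3v$ and $|r-v|\le v^{1/4}$,*
$$
\big|\nabla_x^i(r\partial_r)^j\nabla_n^lf\big|\le\Lambda v^{-5i-\min(l,1)}\quad(1\le i+j+l\le3),\qquad|\mathcal Af-c|\le\Lambda v^{-11/2}.\tag{5.5}
$$
*Then $|b_k[f]|\le CC_0B_k$ on $\{v<v_0\}$, and on $\{v\ge v_0\}$*
$$
|b_k[f]-c|\le C\Lambda v^{-11/2}+C(C_0+\Lambda v^{-2})B_k .\tag{5.6}
$$

**Proof.** By Lemma 2.2 we may take $k=0$. The argument $x$ of $f$ is then translated by an $\mathcal F_0$-measurable vector. We treat this vector, like $\Lambda$ and $c$, as a fixed parameter in Steps 1 and 2. This is legitimate in Step 3 because of (2.3).

Let $v\ge v_0$ and $F(x,V,E)=f(x,\sqrt{2E},V/|V|)$. Consider the region in (5.5), with $|V|$ comparable to $v$. There the derivatives of $F$ of order $l=1,2,3$ in $(V,E)$ are $O(\Lambda v^{-l-1})$, and $\nabla_x\nabla_{V,E}F=O(\Lambda v^{-7})$. With $\mathcal D_w=\nabla_V+w\,\partial_E$, we have along a trajectory
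$$
\frac{dF}{dt}=V\cdot\nabla_xF+\sum_{z\in\omega}G_z(t),\qquad G_z(t)=-\nabla\Phi(X_t-y-wt)\cdot\mathcal D_wF .\tag{5.7}
$$

*Step 1: the effect of one scatterer.* Let $\omega\in\mathcal G$, let $t\in[1,2]$ and let $z$ be slow. Denote by $(X^z,V^z,E^z)$ the trajectory in $\omega+\delta_z$, and by $G^z(t)$ the value of $G_z(t)$ along it. Set
$$\xi=X_t-y-wt,\qquad u=V_t-w .$$

On $[0,2]$ both trajectories have acceleration $O(K)$, and they stay in the region of (5.5). Their velocities relative to $z$ have a component at least $0.9v$ along $V_0$. The two trajectories agree until the first contact with $z$. If $G^z(t)\ne0$, this contact occurred after $t-3/v$, and therefore $|\xi|\le5$. Thus
$$|G^z(t)|\le CK\Lambda v^{-2}\,\mathbf 1_{\mathcal C_t}(z).\tag{5.8}$$

Suppose that $|\xi|\le5$. Then the trajectories agree up to time $t-7/v$. On $[t-7/v,t]$, the difference $\Delta=X^z-X$ satisfies
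$$\ddot\Delta_s=-\nabla\Phi(X^z_s-y-ws)+O(K|\Delta_s|),$$
and hence $\Delta=O(v^{-2})$. On the same interval,
$$
X_s^z-y-ws=\xi-(t-s)u+O(Kv^{-2}),\qquad \frac{d}{ds}(E^z-E)=-w\cdot\nabla\Phi(X^z_s-y-ws)+O(K|\Delta_s|).
$$
Let $J_i=-\int_0^\infty s^i\,\nabla\Phi(\xi-su)\,ds=O(v^{-i-1})$. Integrating the last relations gives
$$
X^z_t-X_t=J_1+O(Kv^{-4}),\qquad V^z_t-V_t=J_0+O(Kv^{-3}),\qquad E^z_t-E_t=w\cdot J_0+O(K^2v^{-3}).
$$
Taylor's formula at $(X_t,V_t,E_t)$ now yields
$$
G^z(t)=-\big(\nabla\Phi(\xi)+\nabla^2\Phi(\xi)J_1\big)\cdot\mathcal D_wF-\big(\nabla\Phi(\xi)\otimes J_0\big):\mathcal D_w^2F+O(K^4\Lambda v^{-6}).\tag{5.9}
$$

*Step 2: averaging over the scatterer.* We integrate (5.9) in $y$, that is, in $\xi$. The term with $\nabla\Phi(\xi)$ alone vanishes. By the definition of $A$ and an integration by parts,
$$-\int\nabla\Phi(\xi)\otimes J_0\,d\xi=A(u),\qquad-\int\nabla^2\Phi(\xi)J_1\,d\xi=(\operatorname{div}A)(u).$$
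The explicit terms therefore give $\mathcal D_w\cdot\big(A(V-w)\mathcal D_wF\big)$.

Put $\mathcal D=\nabla_V+V\partial_E$, so that $\mathcal D_w=\mathcal D-u\,\partial_E$. Since $A(u)$ is symmetric and $A(u)u=0$, we may replace both operators $\mathcal D_w$ by $\mathcal D$. We then integrate in $w$. Extending the integral to $|w|>K$ costs $O(\Lambda v^{-6})$, because $g$ decays rapidly and $|u|^{-2}$ is locally integrable. With $\bar v=|V_t|$ we obtain
$$
\mathcal D\cdot(D\,\mathcal DF)=\big(dD_\parallel+\bar vD_\parallel'\big)\partial_EF+\bar v^2D_\parallel\,\partial_E^2F+\bar v^{-2}D_\perp\Delta_nf ,
$$
where the coefficients are evaluated at $\bar v$. Now $\partial_E=r^{-1}\partial_r$ and $r_t/\bar v=1+O(Kv^{-2})$. By (3.1), (3.2) and (5.5), on $\mathcal G$,
$$
V_t\cdot\nabla_xF+\int_{\rm slow}G^z(t)\,\mu(dz)=(\mathcal Af)_t+O(\Lambda v^{-11/2})=c+O(\Lambda v^{-11/2}).\tag{5.10}
$$

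*Step 3: conditioning on the past.* Define
$$
R=\int_1^2\Big(\mathbf 1_{\mathcal G}(\omega)\,V_t\cdot\nabla_xF+\sum_{z\in\omega\text{ slow}}\mathbf 1_{\mathcal G}(\omega-\delta_z)\,G_z(t)\Big)dt .
$$
On $\mathcal G$ we have $R=f_2-f_1$ by (5.7). At any time, at most $K+1$ terms of the sum are nonzero. Hence on $\mathcal G^c$ we can use
$$|R|+|c|\le CK^2\Lambda v^{-2},\qquad|f_2-f_1|\le CC_0\Gamma_0^5 .$$
The second bound follows from (2.1) and (5.2), and it holds for every $v$.

By (5.8), the scatterers in $S$ contribute to $R$ at most $CK\Lambda v^{-2}N$, where
$$N=\int_1^2\#\{z\in\omega\cap S\text{ slow}:\ \omega-\delta_z\in\mathcal G,\ |X_t-y-wt|\le1\}\,dt .$$
The Mecke formula, (2.3) and the contact argument of Step 1 give $\mathbb EN\le\mathbb E\Omega$.

For the other scatterers, let $\Theta$ be a bounded function of the data at times $s\le0$, supported where $\Lambda$ is bounded. By the Mecke formula and (2.3),
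$$
\mathbb E\Big[\Theta\sum_{z\in\omega\setminus S\text{ slow}}\mathbf 1_{\mathcal G}(\omega-\delta_z)G_z(t)\Big]=\mathbb E\Big[\Theta\,\mathbf 1_{\mathcal G}\int_{{\rm slow}\setminus S}G^z(t)\,\mu(dz)\Big].
$$
Including $S$ in the last integral costs at most $CK\Lambda v^{-2}\Omega$, after integration in $t$. We can then apply (5.10). As $\Theta$ is arbitrary, both assertions follow with
$$
B=\mathbb E\Big[\mathbf 1_{\{v<v_0\}}\Gamma_0^5+\mathbf 1_{\{v\ge v_0\}}\big(\Gamma_0^5\mathbf 1_{\mathcal G^c}+K(\Omega+N)\big)\,\Big|\,\mathcal F_0\Big].
$$
Finally, (5.4) follows from Lemma 2.1, (2.2) and Lemma 5.2. ∎

## 6 Proofs

A property that holds $\nu$-almost everywhere holds $\mathbb P$-almost surely for almost every $V_0$. We only use countably many test functions and integer values of $\lambda$, so one null set of initial velocities suffices.

### 6.1 Ergodic averages

We follow the scheme of Hopf's argument, which compares forward and backward time averages. The link between the past and the future is provided here by one fast scatterer.

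**Lemma 6.1.** *Let $\psi^+$ and $\psi^-$ be bounded measurable functions of the data. Suppose that, for every $T$, $\psi^+$ depends only on the data at times $s\ge T$, and $\psi^-$ only on the data at times $s\le-T$. If $\psi^+=\psi^-$ $\nu$-almost everywhere, then they are almost everywhere constant.*

**Proof.** We allow any initial point $p=(x,V)$, and regard $\psi^\pm$ as functions of $(p,\omega)$. They agree almost everywhere, and we call their common value $\psi$. By the Mecke formula and $g>0$, we also have
$$\psi^+(p,\omega+\delta_z)=\psi^-(p,\omega+\delta_z)\quad\text{for Lebesgue almost every }(p,z),$$
for almost every $\omega$. Fix such an $\omega$, with $\Gamma<\infty$. Constants below may depend on it.

Take $z=(y,mw)$, with $y$ in a bounded set, $1\le|w|\le2$ and $m\to\infty$. Let $\phi_t$ and $\phi^z_t$ be the flows from time $0$ to time $t$ in $\omega$ and in $\omega+\delta_z$. The map
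$$T_z=\phi_1^{-1}\circ\phi_1^z\circ(\phi_{-1}^z)^{-1}\circ\phi_{-1}$$
preserves Lebesgue measure. For $p$ in a compact set and $|t|\le1$, the additional scatterer acts only while $|t|\le C/m$. During this time the particle moves by $O(1/m)$. Therefore
$$
T_zp=p+\frac1m\big(0,J(x-y,w)\big)+O(m^{-2}),\qquad J(\xi,w)=-\int_{\mathbb R}\nabla\Phi(\xi-sw)\,ds,\tag{6.1}
$$
locally uniformly. Similarly, $T_z^{-1}p=p+O(1/m)$.

Let $\mathcal E_z$ be the set of points $p$, in a fixed large ball, whose trajectory in $\omega$ comes within distance $1$ of $z$ at some time $|t|\ge1$. For large $m$ this distance exceeds $2$ at $t=\pm1$. By (2.4) and (2.1),
$$
\int_{1\le|w|\le2}|\mathcal E_z|\,dw\le C\int_1^\infty\frac{m+t^{(1+\delta)/2}}{(mt)^d}\,dt=O(m^{-2}).\tag{6.2}
$$

Suppose that $p$ and $T_zp$ lie in the ball but not in $\mathcal E_z$. Consider the trajectory in $\omega+\delta_z$ which starts at $(\phi^z_{-1})^{-1}\phi_{-1}p$. For $t\le-1$ it has the same data as the trajectory of $p$ in $\omega$. For $t\ge1$ it has the same data as the trajectory of $T_zp$ in $\omega$. Hence $\psi(T_zp)=\psi(p)$ for almost every such $(p,z)$.

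Given $\chi\in C_c^\infty(\mathbb R^{2d})$, we choose the ball large enough and find
$$
\int\psi\,(\chi\circ T_z-\chi)\,dp=\int(\psi-\psi\circ T_z)\,\chi\circ T_z\,dp=O(|\mathcal E_z|).
$$
Multiply by $m$, integrate the absolute value in $(y,w)$, and let $m\to\infty$. By (6.1) and (6.2),
$$\int\psi\ J(x-y,w)\cdot\nabla_V\chi\,dp=0$$
for almost every $(y,w)$, and then for all of them by continuity. The values of $J$ form a rotation invariant set, which is not $\{0\}$ because $\alpha>0$. They therefore span $\mathbb R^d$. We conclude that $\nabla_V\psi=0$ in the sense of distributions, so that $\psi=\psi_0(x)$.

The same argument, with the origin of time at a rational $t$, shows that $\psi=\psi_t(X_t)$ for some function $\psi_t$. For $x$ in a bounded set and $t>0$ small, the map $V\mapsto(X_t-x)/t$ is $C^1$-close to the identity on the unit ball. Thus $\psi_0(x)=\psi_t(x')$ for almost all pairs with $|x-x'|<t/2$, and $\psi_0$ is constant.

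So $\psi$ is a function of $\omega$ alone, and it is invariant under spatial translations. The Poisson process is ergodic under these translations, which concludes the proof. ∎

Let $\pi(V)=e^{-|V|}$, and let $L^1$ denote the space of $\mathcal F$-measurable, $\nu$-integrable functions.

**Proposition 6.2.** *One of the following alternatives holds.*

*(D) For every $b\in L^1$ we have $\sum_{k\ge0}|b|\circ\theta_k<\infty$ almost everywhere.*

*(C) We have $\sum_{k\ge0}\pi(V_k)=\infty$ almost everywhere and, for every $b\in L^1$,*
$$\frac{\sum_{k<n}b\circ\theta_k}{\sum_{k<n}\pi(V_k)}\longrightarrow\frac{\int b\,d\nu}{\int\pi\,dV}\quad\text{almost everywhere.}$$

*In both cases, $\sum_{k<n}b\circ\theta_k=o(n)$ almost everywhere for every $b\in L^1$.*

**Proof.** We apply the Hopf decomposition and Hopf's ratio ergodic theorem [A, Sections 1.1 and 2.2] to the invertible map $\theta_1$. They give the following. The sets $\{\sum_{k\ge0}\pi(V_k)=\infty\}$ and $\{\sum_{k\le0}\pi(V_k)=\infty\}$ agree up to a null set. Outside them, the sums in (D) converge. On them, the forward and the backward ratios both converge to the conditional expectation of $b/\pi$ given the invariant sets, under the finite measure $\pi\nu$.

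By Lemma 6.1, these two sets are null or have null complement. The first case is (D). In the second case, let $b$ depend on the data in a bounded time interval, with $|b|\le C\pi(V_0)$. Lemma 6.1 applies to the upper limits of the forward and backward ratios, which we define as zero where the denominator stays bounded. Hence the conditional expectation is constant. Such functions $b$ are dense in $L^1$, and conditional expectation is a contraction. This proves (C).

In case (C), the choice $b=\mathbf 1_{\{|V_0|\le R\}}$ gives $\limsup n^{-1}\sum_{k<n}\pi(V_k)\le CR^{-d}$ for every $R$. The last assertion follows. ∎

### 6.2 Returns to small speeds

Fix a smooth nondecreasing function $\chi$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For $R\ge1$ set
$$h(r)=\int_0^r\chi(s/R)\,s^{4-d}ds .$$
This function is nonnegative, and it is bounded exactly when $d\ge6$.

**Lemma 6.3.** *If $R$ is large, then $b_0[h]\in L^1$ and $\int b_0[h]\,d\nu>0$.*

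**Proof.** We have $\mathcal Ah=aR^{-1}r^{1-d}\chi'(r/R)$, so that
$$\int\mathcal Ah(|V|)\,dV=a|S^{d-1}| .$$
Conditions (5.2) and (5.5) hold with $c=\mathcal Ah(v)$ and $\Lambda=Cv^{5-d}$, uniformly in $R$. By Proposition 5.3,
$$\big|b_0[h]-\mathcal Ah(|V_0|)\big|\le C(1+|V_0|)^{-d-1/2}+CB .$$
The right-hand side is integrable and independent of $R$. The left-hand side tends to zero almost everywhere as $R\to\infty$, since $0\le h(r)\le r^2\mathbf 1_{\{r\ge R\}}$. By dominated convergence, $\int b_0[h]\,d\nu\to a|S^{d-1}|$. ∎

We fix such an $R$. Notice that $b_k[h]=b_0[h]\circ\theta_k$.

**Proof of Theorem 4.2 (II).** In case (C), every set $\{|V_0|\le\varepsilon\}$ is visited infinitely often, so $\liminf|V_t|=0$.

By (2.2), the sets $\{r_0\le L\}$ and $\{\min_{[0,1]}|V_t|\le L\}$ have finite measure for every $L$. In case (D) we therefore have $r_k\to\infty$ and $|V_t|\to\infty$. It remains to decide which case occurs.

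Let $d\ge6$. The martingale (5.3) for $f=h$ has bounded increments, so it cannot tend to $-\infty$ almost surely. In case (C) it would do so, by Lemma 6.3. Hence (D) holds.

Let $d\le5$, and suppose that (D) holds. Then $\sum_k|b_k[h]|<\infty$. Stop (5.3) at the first $k$ with $\sum_{j\le k}|b_j[h]|>L$. The stopped martingale is bounded below and therefore converges. As $L$ is arbitrary, $H_k[h]$ has a finite limit almost surely.

Given $\mathcal F_k$, the event $\{h(r_{k+1})\le2H_k[h]+1\}$ has probability at least $1/2$. By the conditional Borel–Cantelli lemma it occurs infinitely often. This contradicts $h(r_k)\to\infty$. Hence (C) holds. ∎

### 6.3 The accumulated error

Let
$$
e_k^\lambda=(1+|V_k|)^{-1/2}+\min\big\{(1+|V_k|)^3,\ \lambda^{0.22}(1+|V_k|)^{1.9}\big\}B_k .
$$

**Lemma 6.4.** *Almost everywhere, for every $\varepsilon>0$ and all sufficiently large $\lambda$,*
$$\sum_{k<n}e^\lambda_k\le\varepsilon n+\lambda^{0.8}\qquad\text{for all }n.$$

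**Proof.** By Proposition 6.2, the times $k$ with $|V_k|\le L$ have density zero for every $L$. So the first terms of $e_k^\lambda$ add up to $o(n)$. If $d\ge4$, then $q>3$, and the same holds for $(1+|V_k|)^3B_k$ by (5.4).

Let $d=3$, so that $q=1.9$. In this case $h(r)$ is a Lipschitz function of the energy. By (2.1), the increments $\Delta_k=h(r_{k+2})-h(r_{k+1})$ satisfy $\mathbb E\Delta_k^2\le C(1+k)^{2\delta}$, where $C$ depends on $V_0$. We write
$$
\sum_{k<n}b_k[h]=h(r_{n+1})-h(r_1)-\sum_{k<n}\big(\Delta_k-\mathbb E[\Delta_k|\mathcal F_k]\big).
$$
The even terms and the odd terms of the last sum form two martingales. By the strong law for square integrable martingales, this sum is $o(n^{0.6})$. By Lemma 5.2 and (2.1), $h(r_{n+1})=O(n^{0.68})$.

Lemma 6.3 and alternative (C) now give $\sum_{k<n}b\circ\theta_k=O(n^{0.7})$ for every $b\in L^1$. In particular, the second terms of $e_k^\lambda$ add up to at most
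$$C\lambda^{0.22}n^{0.7}\le\varepsilon n/2+C_\varepsilon\lambda^{0.74},$$
with random constants. ∎

### 6.4 Test functions

Let $\varphi(\zeta,\eta)$ be smooth. We assume that it is either compactly supported, or a function of $\zeta$ alone which is constant for large $\zeta$. With $\zeta=r^5/\lambda$ and $\eta=x/\lambda$, define the perturbed test function
$$
f^\lambda=\lambda\varphi+\frac{r^4\,n\cdot\nabla_\eta\varphi}{(d-1)\alpha\rho}+\frac{r^3\zeta\,(n\otimes n-I/d):\nabla_\eta^2\varphi}{2d(d-1)(\alpha\rho)^2}.
$$
We use the identities
$$\Delta_nn=-(d-1)n,\qquad\Delta_n(n\otimes n-I/d)=-2d\,(n\otimes n-I/d).$$
In $\mathcal Af^\lambda$, the angular part of the second term cancels the transport of the first. The angular part of the third term reduces the transport of the second to $\kappa\zeta\Delta_\eta\varphi$. The radial part of the first term is $25a\zeta\partial_\zeta^2\varphi+5ad\,\partial_\zeta\varphi$. All remaining terms are $O(1/r)$ for $r\ge1$, because the derivatives of $\varphi$ vanish unless $r^5\le C\lambda$. Thus
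$$\mathcal Af^\lambda=\mathcal L\varphi+O\big(r^{-1}\mathbf 1_{\{r^5\le C\lambda\}}\big)\qquad(r\ge1).$$

Set $\Xi_k=(|V_k|^5/\lambda,\ X_k/\lambda)$. In the region of (5.5), $\mathcal L\varphi$ differs from $\mathcal L\varphi(\Xi_k)$ by $O(v^{-3/4}\mathbf 1_{\{v^5\le C\lambda\}})$. Therefore (5.5) holds with
$$c=\mathcal L\varphi(\Xi_k),\qquad\Lambda=C\min(v^5,\lambda)\le Cv^{3.9}\lambda^{0.22}.$$
Condition (5.2) holds uniformly in $\lambda\ge1$. Proposition 5.3 then gives
$$\big|b_k[f^\lambda]-\mathcal L\varphi(\Xi_k)\big|\le C_\varphi\,e_k^\lambda .\tag{6.3}$$

Moreover $|f^\lambda/\lambda-\varphi|\le C\lambda^{-1/5}$, and $\varphi$ is a Lipschitz function of $(r/\lambda^{1/5},x/\lambda)$. By (2.1),
$$|f^\lambda_{k+1}/\lambda-\varphi(\Xi_k)|\le C\Gamma_0^2\lambda^{-1/6}\qquad\text{for }k\le\lambda^{3/2}.$$
Since $\sup_k\mathbb E[\Gamma_0^2|\mathcal F_k]<\infty$ almost surely, we deduce that
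$$\max_{k\le\lambda^{3/2}}\big|\lambda^{-1}H_k[f^\lambda]-\varphi(\Xi_k)\big|\longrightarrow0\quad\text{almost surely}.\tag{6.4}$$

### 6.5 The scaling limit

**Proof of Theorem 4.1.** By (2.1), it suffices to consider the step processes $\Xi^\lambda_t=\Xi_{\lfloor\lambda t\rfloor}$ with integer $\lambda$. Let $\varphi$ belong to a countable subalgebra over $\mathbb Q$ of $C_c^\infty(\mathbb R^{1+d})$ which is dense in $C_c^2$, and fix $T>0$.

By (5.3), (6.3), (6.4) and Lemma 6.4, there are $(\mathcal F_{\lfloor\lambda t\rfloor})$-martingales $M^\lambda$ such that, almost surely,
$$
\sup_{t\le T}\Big|\varphi(\Xi^\lambda_t)-\int_0^t\mathcal L\varphi(\Xi^\lambda_s)\,ds-M_t^\lambda\Big|\longrightarrow0 .\tag{6.5}
$$
Their initial values and jumps are uniformly bounded, because $f^\lambda/\lambda$ is. Stop $M^\lambda$ when its modulus exceeds $\|\varphi\|_\infty+T\|\mathcal L\varphi\|_\infty+1$. Then (6.5) still holds, and by bounded convergence it also holds in $L^1(\mathbb P)$.

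Apply this to $\varphi$ and to $\varphi^2$. For all stopping times $\tau\le T-s$ we obtain
$$\mathbb E\big|\varphi(\Xi^\lambda_{\tau+s})-\varphi(\Xi^\lambda_\tau)\big|^2\le Cs+o(1),$$
where $o(1)$ is uniform in $\tau$ and $s$. By Aldous' criterion, the processes $\varphi(\Xi^\lambda)$ are tight. Their jumps tend to zero by (2.1). Hence the processes $\Xi^\lambda$ are tight in the one-point compactification of $[0,\infty)\times\mathbb R^d$ [EK, Theorem 3.9.1], and their limit points have continuous paths.

By (6.5), every limit point solves the martingale problem for $\mathcal L$, started at the origin, up to its explosion time. The solution of (3.3) is unique and does not explode, so $\Xi^\lambda\Rightarrow(Z,Y)$.

It remains to identify the two laws. Let $Q=2Z/(25a)$, a squared Bessel process of dimension $2d/5$ started at $0$. By [RY, Chapter XI, §1], $Q_1$ has the Gamma law with shape $d/5$ and scale $2$, and
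$$\mathbb E\exp\Big(-\frac{\beta^2}2\int_0^1Q_s\,ds\Big)=(\cosh\beta)^{-d/5}.$$
The first fact gives (I). For (II), observe that
$$\mathbb Ee^{ik\cdot Y_1}=\mathbb E\exp\Big(-\kappa|k|^2\int_0^1Z_s\,ds\Big),$$
and take $\beta^2=25a\kappa|k|^2=25\sigma^2|k|^2/d$. ∎

### 6.6 The growth exponent

**Proof of Theorem 4.2 (I).** Let $T_\lambda$ be the first integer $k\ge0$ with $|V_k|^5>\lambda$, and fix $\varepsilon\in(0,1/5)$. By (2.1), it suffices to show that almost surely
$$\lambda^{1-\varepsilon}\le T_\lambda\le\lambda^{1+\varepsilon}\qquad\text{for all large }\lambda\in\{2^j:j\in\mathbb N\}.$$

Choose $\varphi(\zeta)$ nondecreasing, equal to $\zeta$ on $[0,2]$, constant for $\zeta\ge4$, and such that $\varphi\le\min(\zeta,3)$. Write $H_k=H_k[f^\lambda]\in[0,3\lambda]$. Let $\tau$ be the first $n$ with
$$C_\varphi\sum_{k\le n}e_k^\lambda>a(n+1)+C_\varphi\lambda^{0.8}.$$
By Lemma 6.4, almost surely $\tau=\infty$ for all large $\lambda$.

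For $k<T_\lambda$ we have $\mathcal L\varphi(\Xi_k)=5ad$. Optional stopping in (5.3), together with (6.3), gives
$$(5d-1)\,a\,\mathbb E[T_\lambda\wedge\tau]\le C\lambda .$$
Hence $\mathbb P(T_\lambda\wedge\tau>\lambda^{1+\varepsilon})\le C\lambda^{-\varepsilon}$, and the upper bound follows from the Borel–Cantelli lemma.

For the lower bound, stop at the earliest of $\tau$, $\lfloor\lambda^{1-\varepsilon}\rfloor$ and the first $k$ with $H_k\ge\lambda/2$. Since $\mathcal L\varphi$ is bounded and $\mathbb EH_0\le\mathbb Er_1^5\le C$, we obtain
$$
\mathbb P\Big(\max_{k\le\tau\wedge\lambda^{1-\varepsilon}}H_k\ge\frac\lambda2\Big)\le\frac{C(\lambda^{1-\varepsilon}+\lambda^{0.8})}{\lambda}\le C\lambda^{-\varepsilon}.
$$
By the Borel–Cantelli lemma and (6.4), almost surely for large $\lambda$ we have $\varphi(\Xi_k)<1$ for all $k\le\lambda^{1-\varepsilon}$. Thus $T_\lambda>\lambda^{1-\varepsilon}$. ∎

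## Appendix A. The diffusion matrix

The correlation
$$\int\nabla\Phi(\xi)\otimes\nabla\Phi(\xi-x)\,d\xi=-\nabla^2(\Phi*\Phi)(x)$$
is a symmetric matrix and an even function of $x$. In the definition of $A$ we can therefore replace $\int_0^\infty ds$ by $\frac12\int_{\mathbb R}ds$. Integrating along the direction of $u$ and using radial symmetry, we find
$$
A(u)=\frac1{2|u|}\int_{u^\perp}\nabla\bar\Phi\otimes\nabla\bar\Phi\,dx'=\frac\alpha{|u|}\Big(I-\frac{u\otimes u}{|u|^2}\Big).
$$
The Fourier transform of $\bar\Phi$ is the restriction to a hyperplane of the radial function $\hat\Phi\not\equiv0$. Hence $\alpha>0$.

Let $w_\perp$ be the component of $w$ orthogonal to $n$. Since $g$ is radial, $D$ has the form stated in Section 3, with
$$
D_\parallel=\alpha\int\frac{|w_\perp|^2g(w)}{|vn-w|^3}\,dw,\qquad D_\parallel+(d-1)D_\perp=(d-1)\alpha\int\frac{g(w)}{|vn-w|}\,dw .
$$
These integrands and their first derivatives in $v$ have singularities of order at most $|vn-w|^{-2}$, which are integrable. The region $|w|>v/2$ thus contributes less than any power of $1/v$. In the remaining region we expand in $w/v$, and the odd terms cancel. Since $\int|w_\perp|^2g\,dw=(d-1)\rho\sigma^2$, this gives (3.1).
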